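\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PPr}{\mathbb{P}}
\newcommand{\Y}{\mathcal{Y}}

\title[Strong spatial mixing for the Potts model on trees]{Strong spatial mixing up to the uniqueness threshold for the anti-ferromagnetic Potts model on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q\geq 3$ and $d\geq 2$ with $q\neq d+1$. We show that the $q$-state anti-ferromagnetic Potts model with parameter $w\in[0,1)$ has strong spatial mixing on all trees of maximum degree $d+1$ if and only if $w\geq 1-\frac{q}{d+1}$, that is, exactly when the Gibbs measure on the $(d+1)$-regular tree is unique. The decay is exponential above this threshold and has the optimal order $n^{-1/2}$ at it. In particular, proper colorings of trees of maximum degree $\Delta$ have strong spatial mixing with $\Delta+1$ colors. For $q=d+1$ we obtain strong spatial mixing when $w\geq\frac1{d+2}$.
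\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite graph, let $q\geq2$ be an integer and let $w\in[0,1)$. The \emph{anti-ferromagnetic Potts model} on $G$ is the random coloring $\mathbf\Phi:V\to[q]$ for which $\PPr_G[\mathbf\Phi=\sigma]$ is proportional to $w^{m(\sigma)}$, where $m(\sigma)$ counts the edges whose ends have the same color. For $w=0$ this is a uniformly random proper coloring.

On the infinite $(d+1)$-regular tree $\mathbb T_d$ the model undergoes a phase transition at
\[
w_c:=\max\Big\{0,\,1-\frac q{d+1}\Big\}.
\]
There are several Gibbs measures when $w<w_c$ \cite{PLM}, and also when $w=0$ and $q=d+1$. Uniqueness for all other parameters was a folklore conjecture. It was proved for $w=0$ by Jonasson \cite{Jon}, for $q=3$ and for $q=d=4$ by Galanis, Goldberg and Yang \cite{GGY}, and for $q=4$ and $d\geq4$ by de Boer, Buys and Regts \cite{dBBR}, whose paper is our starting point. The case of large $d$ was settled in \cite{BdBBR}, and the whole conjecture was recently proved by Wu, Xu and Yang \cite{WXY}.

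Uniqueness says that the colors of distant vertices hardly affect the root. Here we ask whether this remains true after the colors of arbitrary other vertices, possibly close to the root, have been fixed. This stronger property is the one behind correlation decay algorithms \cite{Wei} and behind rapid mixing on graphs of large girth \cite{CLMM}.

\subsection*{Strong spatial mixing and main result}

\begin{definition}
Let $\varepsilon_n\to0$. The Potts model has \emph{strong spatial mixing with rate $\varepsilon_n$} on trees of maximum degree $d+1$ if the following holds. Let $T$ be a finite tree with all degrees at most $d+1$, let $r$ be a vertex and let $\Lambda\subseteq V(T)\setminus\{r\}$. Let $\tau,\tau':\Lambda\to[q]$ have positive probability and agree on the vertices of $\Lambda$ at distance less than $n$ from $r$. Then for every $i\in[q]$,
\[
\Big|\PPr_T[\mathbf\Phi(r)=i\mid \mathbf\Phi\!\restriction_\Lambda=\tau]-\PPr_T[\mathbf\Phi(r)=i\mid \mathbf\Phi\!\restriction_\Lambda=\tau']\Big|\leq\varepsilon_n .
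\]
\end{definition}

Strong spatial mixing implies uniqueness on $\mathbb T_d$: let $\tau'$ be obtained from $\tau$ by permuting the colors and use \cite[Lemma 1.3]{dBBR}. For $q=2$ it holds for all $w>w_c$ \cite{SST}. For $q\geq3$ the known results stop short of the threshold. For proper colorings, Efthymiou, Galanis, Hayes, \v Stefankovi\v c and Vigoda \cite{EGHSV} proved it for $q>1.59d$, and Chen, Liu, Mani and Moitra \cite{CLMM} for $q\geq d+4$. For $w>0$, Bencs, Berrekkal and Regts \cite{BBR} proved it when $d+1\geq\frac{e-1/2}{e-1}q$ and $w\geq1-\frac q{d+1}\big(1-\frac{K}{d+1}\big)$, where $K>0$ is a constant. Our main result reaches the threshold for all $q\neq d+1$.

\begin{main}
Let $q\geq3$, $d\geq2$ and $w\in[w_c,1)$. If $q=d+1$, assume moreover that $w\geq\frac1{d+2}$. Then the $q$-state Potts model has strong spatial mixing on trees of maximum degree $d+1$, with rate
\begin{enumerate}
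\item[(i)] $C\varrho^{\,n}$ if $w>1-\frac q{d+1}$,
\item[(ii)] $Cn^{-1/2}$ if $w=1-\frac q{d+1}$.
\end{enumerate}
The constants $C>0$ and $\varrho\in(0,1)$ depend only on $q$, $d$ and $w$.
\end{main}

For $q\neq d+1$, strong spatial mixing on trees is therefore equivalent to uniqueness on $\mathbb T_d$. The case $w=0$ of (i) covers proper colorings with $q\geq d+2$, which is best possible. The order $n^{-1/2}$ in (ii) is best possible too, since it is attained even when only the leaves are colored; see \cite{GWY} and \cite[Corollary 1.2]{WXY}. The only parameters in the uniqueness regime that we leave open are $q=d+1$ with $0<w<\frac1{d+2}$.

The arguments of \cite{dBBR,WXY} show that the tree recursion moves marginals towards the uniform distribution. Once nearby vertices are colored, the marginals need not approach any fixed point, and two arbitrary trajectories have to be compared. We do this with a length function on the space of marginals that the recursion never expands. The proof does not use the earlier uniqueness theorems.

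\medskip
\noindent{\bf Organization.} Section~\ref{sec:setup} introduces the length function and states the contraction property. Section~\ref{sec:proof} proves this property and the Main Theorem, using three scalar inequalities that are established in Section~\ref{sec:ineq}. Section~\ref{sec:conclude} discusses total influence and the remaining case.

\section{Approach and setup}\label{sec:setup}

Write $\theta=1-w$. Under the hypotheses of the Main Theorem we are in one of the cases
\[
\text{(A)}\quad q\geq d+1\ \text{ and }\ \theta(d+2)\leq q,\qquad\qquad \text{(B)}\quad 3\leq q\leq d\ \text{ and }\ \theta(d+1)\leq q .
\]
We assume that $w>0$, and recover $w=0$ as a limit at the end. Put $w_1=\min\{w,1/4\}$. In case (B) we have $\theta\leq \frac q{q+1}\leq\frac q4$, and hence
\begin{equation}\label{eq:qw}
qw\geq 3/4\qquad\text{and}\qquad qw_1\geq\theta .
\end{equation}
Throughout, $t(y)=-\log(1-y)$, and $|\cdot|$ is the Euclidean norm.

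\subsection{Messages and the tree recursion}

Root $T$ at $r$ and fix a boundary condition $\tau$. Vertices in $\Lambda$ are called \emph{pinned} and the others \emph{free}. The \emph{message} of a vertex $v$ is $\theta$ times the distribution of its color in the subtree below $v$, given $\tau$. A vertex pinned to color $k$ thus has message $\theta e_k$. If $v$ is free and its children have messages $y^1,y^2,\dots$, then summing over the colors of the children shows that the message of $v$ is
\begin{equation}\label{eq:rec}
y_i=\frac{\theta P_i}{\sum_kP_k},\qquad\text{where}\quad P_i=\prod_j(1-y^j_i).
\end{equation}
Every vertex other than $r$ has at most $d$ children. Let
\[
\Y=\Big\{y\in(0,4/7]^q:\ \sum_iy_i=\theta\Big\},\qquad \bar y=(\theta/q,\dots,\theta/q).
\]

\begin{lemma}\label{lem:domain}
If \eqref{eq:rec} is applied to at most $d$ nonnegative vectors with sum $\theta$, then $y\in\Y$.
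\end{lemma}

\subsection{A length function}

For $y\in\Y$ we call $b$ a \emph{shift} if $0\leq b\leq\frac38\min_it(y_i)$, and we put
\[
K(y,b)=2-\frac1\theta\sum_i\big(t(y_i)-b\big).
\]
Since $t(y_i)/y_i\leq\frac74\log\frac73<\frac32$, we have $\frac12<K(y,b)<2$. For a tangent vector $\dot y$ at $y$ define $\|\dot y\|_y\geq 0$ by
\begin{equation}\label{eq:norm}
\|\dot y\|_y^2=\min_{b}\ \frac1{K(y,b)}\sum_i\frac{h_i^2}{t(y_i)-b},\qquad h_i=\frac{\dot y_i}{1-y_i},
\end{equation}
where the minimum is over all shifts. No triangle inequality will be needed.

The idea of contracting a weighted Euclidean norm, with an extra weight at each vertex, is due to \cite{CLMM} and is also used in \cite{BBR}. For $w=0$, replacing $t(y_i)-b$ by $y_i$ turns the sum in \eqref{eq:norm} into the quadratic form of \cite{CLMM}. Our weights are instead affine in the logarithmic messages $t(y_i)$. These add up over the children, which is also the reason for the log convexity in \cite{dBBR}. As a result, many unequal children can be replaced by a single vector without loss at the uniform message. The shift uses the fact that \eqref{eq:rec} is unchanged when a vector $1-y^j$ is rescaled.

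\begin{proposition}\label{prop:contract}
Consider \eqref{eq:rec} with at most $d$ children. Suppose that some of them are pinned, and that the others have messages $y^j\in\Y$ and tangent vectors with $\|\dot y^j\|_{y^j}\leq\ell$. Then the resulting tangent vector at $y$ satisfies
\[
\|\dot y\|_y\leq\ell\Big(1+\frac{\varepsilon}{2d}\Big)^{-1/2},\qquad
\varepsilon=\begin{cases}1&\text{in case (A)},\\ 2\big(\frac q\theta-d-1\big)+c_0|y-\bar y|^2&\text{in case (B)},\end{cases}
\]
where $c_0>0$ depends only on $q$, $d$ and $w$.
\end{proposition}

The normalization in \eqref{eq:rec} couples the colors. The next lemma deals with this through a condition that can be checked one color at a time.

\begin{lemma}\label{lem:center}
Let $y\in\Y$, and let $\alpha$, $c_1,\dots,c_q$ and $g_1,\dots,g_q$ be positive numbers with
\[
g_i\leq\frac{2\alpha}{y_i}-\frac{\alpha^2}{c_i(1-y_i)^2}\qquad\text{for all }i.
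\]
For $H\in\mathbb R^q$ put $\bar H=\frac1\theta\sum_ky_kH_k$ and $h_i=\frac{y_i}{1-y_i}(H_i-\bar H)$. Then $\sum_ih_i^2/c_i\leq\sum_iH_i^2/g_i$.
\end{lemma}

\subsection{Proofs of Lemma~\ref{lem:domain} and Lemma~\ref{lem:center}}

\begin{proof}[Proof of Lemma~\ref{lem:domain}]
We have $w^d\leq P_k\leq1$ and $P_k\geq1-\sum_jy^j_k$, so
\begin{equation}\label{eq:Z}
\sum_kP_k\geq q-\theta d .
\end{equation}
In case (A) this gives $y_i\leq1/2$.

In case (B), note that $\sum_{k\neq i}P_k$ is affine in each $y^j$. Its minimum is therefore attained when all children are pinned, and it then equals $\sum_{k\neq i}w^{n_k}$ with $\sum_kn_k\leq d$. By convexity, $w^n\geq w-(n-1)w\theta$ for all integers $n\geq0$. Hence
\[
1+\sum_{k\neq i}P_k\geq1+w\big(q-1-\theta(d+1-q)\big)\geq1+w(\theta q-1)=\theta(1+qw).
\]
As $P_i\leq 1$, we get $y_i\leq1/(1+qw)\leq4/7$ from \eqref{eq:qw}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
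Let $Q=\sum_ih_i^2/c_i$, and put
\[
p_i=\frac{y_ih_i}{c_i(1-y_i)},\qquad \xi_i=p_i-\frac{y_i}\theta\sum_kp_k .
\]
We have $\sum_i\xi_i=0$ and $\sum_iy_i(H_i-\bar H)=0$. It follows that $\sum_i\xi_iH_i=\sum_ip_i(H_i-\bar H)=Q$ and that $\sum_i\xi_i^2/y_i=\sum_i\xi_ip_i/y_i$. Consequently
\[
\sum_ig_i\xi_i^2\leq\sum_i\frac1{c_i}\Big(\frac{2\alpha\xi_ih_i}{1-y_i}-\frac{\alpha^2\xi_i^2}{(1-y_i)^2}\Big)\leq\sum_i\frac{h_i^2}{c_i}=Q .
\]
The Cauchy--Schwarz inequality now gives $Q^2=(\sum_i\xi_iH_i)^2\leq Q\sum_iH_i^2/g_i$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The first three subsections prove Proposition~\ref{prop:contract}. We may assume that at least one child is free, since otherwise $\dot y=0$.

\subsection{Adding up the children}

For each free child $j$ let $b_j$ attain the minimum in \eqref{eq:norm}, and let $n_i$ be the number of children pinned to color $i$. With sums running over the free children, put
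\[
H_i=\sum_j\frac{\dot y^j_i}{1-y^j_i},\qquad T_i=\sum_j\big(t(y^j_i)-b_j\big)>0,\qquad S=\sum_jK(y^j,b_j)\in(0,2d).
\]
Applying the Cauchy--Schwarz inequality to each $H_i$ yields
\begin{equation}\label{eq:CS}
\sum_iH_i^2/T_i\leq\ell^2S .
\end{equation}
Differentiating \eqref{eq:rec} gives
\begin{equation}\label{eq:deriv}
\dot y_i=-y_i(H_i-\bar H),
\end{equation}
with $\bar H$ as in Lemma~\ref{lem:center}. Moreover, \eqref{eq:rec} can be written as
\[
y_i=\frac{W_i}N,\qquad\text{where}\quad W_i=w^{n_i}e^{-T_i}\leq1,\quad N=\frac1\theta\sum_kW_k .
\]
Since $W_i\geq P_i$, \eqref{eq:Z} shows that $N\geq2$ in case (A) and $N\geq1$ in case (B). Finally, set
\[
\psi_i=2-2\theta n_i-T_i,\qquad \hat S=\frac1\theta\sum_i\psi_i-2 .
\]
There are at most $d-\sum_in_i$ free children, so $S\leq 2(d-\sum_in_i)-\frac1\theta\sum_iT_i$. In other words,
\begin{equation}\label{eq:Shat}
S+2\Big(\frac q\theta-d-1\Big)\leq\hat S .
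\end{equation}

The following lemma lets us treat a pinned color as a fraction $\nu_i$ of an unpinned one.

\begin{lemma}\label{lem:pins}
Let $\nu_i=1$ if $W_i>w_1$ and $\nu_i=4w_1$ otherwise. Then
\[
\psi_i\leq\nu_i\big(2+\log(W_i/\nu_i)\big)-(1-\nu_i)(1-W_i/w_1).
\]
\end{lemma}

\begin{proof}
We drop the index $i$. If $\nu=1$, then $n=0$ or $w\geq1/4$. For $w\geq1/4$ we have $2\theta\geq\log(1/w)$. Either way $\psi\leq2+\log W$, as required.

Otherwise $w<1/4$ and $x:=W/w\leq1$, and the claim reads
\[
\psi-4w\log x\leq4w(2-\log4)-(1-4w)(1-x).
\]
For $n=0$ and $n=1$, the quantity $\psi-\log x$ equals $2+\log w$ and $2w$ respectively. Both are at most $4w(2-\log4)$; for the first, note that $(2+\log w)/w$ increases on $(0,1/4]$. The claim then follows from $\log x\leq x-1$. For $n\geq2$,
\[
\psi-4w\log x=2w-(n-1)(2\theta+4w\log w)-(1-4w)T\leq2w-(1-4w),
\]
because $2\theta+4w\log w-(1-4w)=1+2w+4w\log w\geq1-4e^{-3/2}>0$.
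\end{proof}

Note that $(1-\nu_i)(1-W_i/w_1)\geq0$ for every $i$. In case (B), \eqref{eq:qw} gives
\begin{equation}\label{eq:nu}
\sum_i\nu_i\geq4\theta .
\end{equation}

\subsection{Choice of the shift}\label{sec:shift}

For $\eta\in(0,3/10]$ define
\begin{equation}\label{eq:param}
\begin{gathered}
D=\frac{1-\eta}\eta,\qquad M=M(\eta)=\frac{e^{\eta-1}}\eta,\qquad B=t(\eta)-\eta,\\
\Theta(x)=\Theta_\eta(x)=2x+D\big(2x-t(x)+B\big)-2-\log(Mx).
\end{gathered}
\end{equation}
One may think of $\eta$ as the entry of the uniform message of a critical model with $D$ children. The function $M$ is decreasing, and $M(1/4)=1.889\ldots$. For $x>0$ we call the pair $(\eta,x)$ \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\eta\leq1/4$ and $x\leq1/M$;
\item[(b)] $\eta=1/4$ and $x\leq4/7$;
\item[(c)] $1/4\leq\eta\leq3/10$ and $x\leq0.47$.
\end{enumerate}
Theorem~\ref{thm:ineq} below lists the inequalities that we need for admissible pairs. We choose $\eta$ as follows.
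\begin{enumerate}
\item[(a)] If $N\geq M(1/4)$, let $M(\eta)=N$.
\item[(b)] If $N<M(1/4)$ and $\max_iy_i>0.47$, let $\eta=1/4$.
\item[(c)] If $N<M(1/4)$ and $\max_iy_i\leq0.47$, let $M(\eta)=\max\{N,M(3/10)\}$.
\end{enumerate}
Every pair $(\eta,y_i)$ is then admissible. So is every pair $(\eta,\tilde y_i)$, where $\tilde y_i=y_i/\nu_i$, because $\nu_i<1$ implies $\tilde y_i\leq1/(4N)$. Put
\[
s=\log(M/N)\geq0 .
\]
In case (A) the first alternative applies, so $s=0$. We take the shift
\[
b=0\ \text{ in case (A)},\qquad b=\min\Big\{B,\ \tfrac38\min_it(y_i)\Big\}\ \text{ in case (B)},
\]
and write $K=K(y,b)$.

\begin{lemma}\label{lem:budget}
If $c_0=c_0(q,d,w)\in(0,0.003]$ is small enough, then $S+\varepsilon+4s\leq DK$.
\end{lemma}

\begin{proof}
By definition,
\[
\theta(DK-\hat S)=Dqb+\sum_i\big[2y_i+D(2y_i-t(y_i))-\psi_i\big].
\]
We have $t(y_i)\leq\nu_it(\tilde y_i)$ by convexity, and $W_i/\nu_i=e^{-s}M\tilde y_i$. Lemma~\ref{lem:pins}, together with \eqref{eq:nu} if $s>0$, therefore gives
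\begin{equation}\label{eq:budget}
\theta(DK-\hat S-4s)\geq Dqb+\sum_i\Big[\nu_i\big(\Theta(\tilde y_i)-DB\big)+(1-\nu_i)\Big(1-\frac{W_i}{w_1}\Big)\Big].
\end{equation}
By Theorem~\ref{thm:ineq}(2) the $i$th summand is at least $-0.525\,y_i$. In case (A) this gives $DK\geq\hat S-0.525\geq S+1$, by \eqref{eq:Shat}.

In case (B) it suffices, again by \eqref{eq:Shat}, to bound the right-hand side of \eqref{eq:budget} from below by $\theta c_0|y-\bar y|^2$. Note that $|y-\bar y|\leq1$.

Suppose first that $b=B$. The right-hand side is then at least
\[
\sum_i\big[\nu_i\Theta(\tilde y_i)+(1-\nu_i)DB\big],
\]
and all terms are nonnegative by Theorem~\ref{thm:ineq}(1). As $N\leq q/\theta$, the parameter $\eta$ is bounded away from $0$. If some $\nu_i<1$, the sum is at least $(1-4w)DB$, which is bounded below by a positive constant. Otherwise Theorem~\ref{thm:ineq}(1) bounds it below by a constant multiple of $\sum_i(y_i-\eta)^2\geq|y-\bar y|^2$.

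Suppose next that $b=\frac38t(y_k)$ for some $k$, and let $x=My_k/w_1$. Using \eqref{eq:qw} and $D/M=(1-\eta)e^{1-\eta}\geq0.7e^{0.7}$, we get
\[
Dqb\geq\frac38\cdot\frac DM\,qw_1x\geq0.528\,\theta x .
\]
If $x<1$, then $W_k/w_1\leq x<1$, so $\nu_k=4w_1$ and $4M\tilde y_k=x$. In that case Theorem~\ref{thm:ineq}(2) shows that the $k$th summand in \eqref{eq:budget} is at least $-0.525\,y_k+0.528(1-x)$. For every $x$, the right-hand side of \eqref{eq:budget} is thus at least
\[
0.528\,\theta x+0.528\max\{0,1-x\}-0.525\,\theta\geq0.003\,\theta. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:small}
Let $L=\eta+\log(2-2\eta)$. If $s>0$, then $S+\varepsilon+4s\leq4L$.
\end{lemma}

\begin{proof}
We are in case (B), so $S+\varepsilon\leq\hat S+0.003$. The function $E(x)=ex-2-\log x$ is nonnegative, and it is increasing for $x\geq1/e$. Lemma~\ref{lem:pins} gives $\psi_i\leq eMy_i-\nu_is-\nu_iE(M\tilde y_i)$. By \eqref{eq:nu} and $\theta\leq 1$,
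\[
\hat S+4s\leq eM-2-\sum_i\nu_iE(M\tilde y_i).
\]
In alternative (c), $s>0$ forces $\eta=3/10$. Then $eM-2<2.5$, whereas $4L>2.54$. In alternative (b) some $y_i$ exceeds $0.47$, and $\nu_i=1$ because $N\geq1$. Then
\[
\hat S+4s\leq eM-2-E(0.47M)<3.137-0.532=2.605,
\]
whereas $4L>2.62$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contract}}

Let $\lambda=(S+\varepsilon)/(DK)$. By Lemmas~\ref{lem:budget} and~\ref{lem:small},
\begin{equation}\label{eq:lambda}
1-\lambda\geq\frac{4s}{S+\varepsilon+4s}\geq\frac sL\geq0 .
\end{equation}
Put $\alpha=(1-\eta)^2$, $c_i=t(y_i)-b$ and $U_i=-\log(My_i)$. Minimizing over $y_i>0$ shows that
\[
\frac{2\alpha}{Dy_i}-U_i\geq L,
\]
with equality at $y_i=2\eta(1-\eta)$. Since $c_i\geq\max\{t(y_i)-B,\frac58t(y_i)\}$, Theorem~\ref{thm:ineq}(3) and \eqref{eq:lambda} give
\begin{align*}
\frac{2\lambda\alpha}{y_i}-\frac{(\lambda\alpha)^2}{c_i(1-y_i)^2}
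&\geq\lambda^2DU_i+\lambda(1-\lambda)\frac{2\alpha}{y_i}\\
&\geq\lambda D\big(U_i+(1-\lambda)L\big)\geq\lambda D(U_i+s)\geq\lambda DT_i .
\end{align*}
The last step uses $U_i+s=-\log W_i\geq T_i$. We can therefore apply Lemma~\ref{lem:center} with $g_i=\lambda DT_i$ and with $\lambda\alpha$ in place of $\alpha$. By \eqref{eq:deriv} and \eqref{eq:CS},
\[
\|\dot y\|_y^2\leq\frac1{\lambda DK}\sum_i\frac{H_i^2}{T_i}\leq\frac{\ell^2S}{S+\varepsilon}\leq\frac{\ell^2}{1+\varepsilon/(2d)} .
\]
This proves the proposition.\qed

\subsection{Proof of the Main Theorem}

For $y,y'\in\Y$ let $\dist(y,y')$ be the infimum of all $\ell$ for which there is a $C^1$ path $\gamma:[0,1]\to\Y$ from $y$ to $y'$ with speed $\|\dot\gamma\|_\gamma\leq\ell$ throughout. From $t(y_i)<1$ and $K<2$ we get $|\dot y|\leq2\|\dot y\|_y$, so $|y-y'|\leq2\dist(y,y')$. In the other direction, the shift $b=0$ gives
\begin{equation}\label{eq:upper}
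\|\dot y\|_y^2\leq11\sum_i\dot y_i^2/y_i .
\end{equation}
The path $\gamma(x)=\cos^2(\pi x/2)\,y+\sin^2(\pi x/2)\,y'$ satisfies $\dot\gamma_i^2/\gamma_i\leq\pi^2\max\{y_i,y_i'\}$. Hence $\dist(y,y')\leq15$ for all $y,y'\in\Y$.

Consider a free vertex $v\neq r$ in a tree of maximum degree $d+1$, and two boundary conditions that agree on the descendants of $v$ within distance $m$ of $v$. The two messages $y,y'$ of $v$ lie in $\Y$ by Lemma~\ref{lem:domain}. Let $\delta_m\leq15$ be the supremum of $\dist(y,y')$ over all such situations.

Let $m\geq1$ and $\ell>\delta_{m-1}$. The pinned children of $v$ have the same colors under both boundary conditions. Join the two messages of each free child by a path of speed at most $\ell$. Then \eqref{eq:rec} produces a path $\gamma$ in $\Y$ from $y$ to $y'$, whose speed is bounded by Proposition~\ref{prop:contract}.

In part (i), $\varepsilon$ is bounded below by a positive constant. So $\delta_m\leq\varrho\,\delta_{m-1}$ for some $\varrho<1$, and $\delta_m\leq15\varrho^{\,m}$.

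In part (ii), the speed of $\gamma$ is at most $\ell(1-c_1|\gamma-\bar y|^2)$ for a constant $c_1\in(0,1)$. Reparametrizing the path gives
\[
\dist(y,y')\leq\ell-c_1\ell\int_0^1|\gamma(x)-\bar y|^2\,dx .
\]
Let $a=|y-y'|\leq2\ell$. One end of $\gamma$ is at Euclidean distance at least $a/2$ from $\bar y$, and $|\dot\gamma|\leq2\ell$. Thus $|\gamma-\bar y|\geq a/4$ on an interval of length $a/(8\ell)$, and $\dist(y,y')\leq\ell-c_1a^3/128$. All entries of $y$ and $y'$ are at least $\theta w^d/q$. Applying \eqref{eq:upper} along the segment between them shows that $\dist(y,y')$ is at most a constant multiple of $a$. We conclude that $\delta_m+c_2\delta_m^3\leq\delta_{m-1}$ for a constant $c_2>0$. If $\delta_m>0$, this implies
\[
\delta_m^{-2}-\delta_{m-1}^{-2}\geq \frac{c_2}{1+225c_2},
\]
so $\delta_m=O(m^{-1/2})$.

Now let $\tau,\tau'$ agree at distance less than $n$ from $r$, where $n\geq2$. For each free child of $r$, the two messages differ by at most $2\delta_{n-2}$ in every coordinate. The function $t$ is $\frac73$-Lipschitz on $[0,4/7]$, so at the root each $\log P_i$ changes by at most $5(d+1)\delta_{n-2}$. The marginal probabilities $P_i/\sum_kP_k$ then change by at most $10(d+1)\delta_{n-2}$. This proves the theorem for $w>0$.

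If $w=0$, then $q\geq d+2$, and case (A) applies to every positive value of $w$ with the same constants $C$ and $\varrho=(1+\frac1{2d})^{-1/2}$. On a fixed tree, the conditional probabilities given a boundary condition that has positive probability at $w=0$ are continuous at $w=0$. Letting $w\downarrow0$ completes the proof.\qed

\section{Proof of the inequalities}\label{sec:ineq}

In this section $y$ is a real number, and we use the notation \eqref{eq:param}.

\begin{theorem}\label{thm:ineq}
Let $(\eta,y)$ be admissible.
\begin{enumerate}
\item For each $\eta_0>0$ there is a constant $c(\eta_0)>0$ such that $\Theta(y)\geq c(\eta_0)(y-\eta)^2$ whenever $\eta\geq\eta_0$. In particular $\Theta(y)\geq0$.
\item $\Theta(y)-DB+0.525\,y\geq0.528\max\{0,1-4My\}$.
\item If $\alpha=(1-\eta)^2$ and $c\geq\max\{t(y)-B,\frac58t(y)\}$, then
\[
-D\log(My)\leq\frac{2\alpha}y-\frac{\alpha^2}{c(1-y)^2}.
\]
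\end{enumerate}
\end{theorem}

We write $z=y/\eta$ and $\rho=1/D\leq3/7$, so that $1+\rho=1/(1-\eta)=\rho/\eta$. Comparing coefficients with the series $B=\sum_{k\geq2}\eta^k/k$ gives
\begin{equation}\label{eq:B}
DB\leq\frac\eta2-\frac{\eta^2}6\qquad\text{and}\qquad B\geq\frac{\eta^2}{2(1-2\eta/3)} .
\end{equation}

\subsection{Inequalities (1) and (2)}

We have $\Theta(\eta)=0$, and differentiation shows that
\begin{equation}\label{eq:Theta}
\Theta(y)=\int_\eta^y\Big(\frac1\eta-\frac1x\Big)\frac{1-2x}{1-x}\,dx .
\end{equation}
Thus $\Theta>0$ on $(0,1/2]\setminus\{\eta\}$, and $\Theta$ decreases beyond $1/2$. An admissible pair with $y>1/2$ has $\eta\leq1/4$ and $y\leq4/7$. For such $\eta$, discarding the integral over $[\eta,1/4]$ gives
\[
\Theta_\eta(4/7)\geq\Theta_{1/4}(4/7)+\Big(\frac1\eta-4\Big)\Big(\frac9{14}-\log\frac74\Big)\geq\frac{18}7-\log\frac{16}7-3\log\frac74>0.06 .
\]
Since also $\Theta''(\eta)>0$ and $\Theta(y)\to\infty$ as $y\to0$, inequality (1) follows by compactness.

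For (2), we first show that the left-hand side is nonnegative. If $z\geq1$, this is immediate from (1) and \eqref{eq:B}. If $z=1-v<1$, then \eqref{eq:Theta} gives $\Theta(y)\geq(1-\rho)v^2/2\geq\frac27v^2$. By \eqref{eq:B}, the left-hand side is then at least
\[
\frac27v^2-0.525\,\eta v+\frac\eta{40}+\frac{\eta^2}6\geq\frac\eta{40}-\Big(\frac78\cdot0.525^2-\frac16\Big)\eta^2\geq\frac\eta{40}-0.075\,\eta^2>0 .
\]

Now let $x=4My\leq1$. Then $y\leq e\eta/4<\eta$, so $Dt(y)\leq yDt(\eta)/\eta\leq(D+\frac12)y$. Moreover $(2+D)/M=(1+\eta)e^{1-\eta}\geq1.3e^{0.7}>2.6$. The difference between the two sides of (2) is therefore at least
\[
0.65x-2+\log4-\log x-0.528(1-x)\geq\log1.178+\log4-1.528>0.02,
\]
where we used $ax-\log x\geq1+\log a$. This proves (2).

\subsection{Inequality (3)}

Put $x=z-1$, $u=\rho x$ and $\mu=(1-y)/(1-\eta)=1-u$. Let $\varphi(z)=z\log z-z+1\geq0$. Inequality (3) is equivalent to
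\begin{equation}\label{eq:three}
X\cdot\frac{\mu^2c}y\geq1,\qquad\text{where}\quad X=2+\frac{Dy}\alpha\log(My)=1+u+(1+\rho)\varphi(z)>0 .
\end{equation}

Define $y_*$ by $t(y_*)=\frac83B$. Then $t(y_*)<0.16$ and $y_*/\eta<0.51<e^{-\eta}$. The function $X$ is decreasing for $z\leq e^{-\eta}$, and $\mu^2t(y)/y$ is decreasing as well. So if \eqref{eq:three} holds at $y_*$ with $c=t(y_*)-B=\frac58t(y_*)$, then it holds for all $y\leq y_*$ with $c=\frac58t(y)$. We may therefore assume that $y\geq y_*$ and $c=t(y)-B=\eta-\log\mu$. With this value of $c$,
\[
\frac{\mu^2c}y=\mu-\frac{\mu\varphi(\mu)}y .
\]
We use the bounds
\[
\varphi(1+x)\geq\frac{x^2}{2(1+x/3)}\qquad\text{and}\qquad \mu\varphi(\mu)\leq\frac{u^2}2-\frac{u^3}3 .
\]
The first holds for all $x>-1$ and is familiar from proofs of Pinsker's inequality. The second is Taylor's theorem, since the fourth derivative of $\mu\varphi(\mu)$ is negative. It thus suffices to prove
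\[
\Big(1+u+\frac{(1+\rho)x^2}{2(1+x/3)}\Big)\Big(1-u-\frac{\rho(1+\rho)x^2(1-2u/3)}{2z}\Big)\geq1 .
\]
The left-hand side equals $1+\frac{(1+\rho)x^2}{2(1+x/3)}(1-\Xi)$, where
\[
\Xi=u+2\eta\Big(\rho+\frac u3\Big)+\frac\rho z\Big(1-\frac{2u}3\Big)A,\qquad A=1+\frac x3+\frac{x^2}2+u\Big(1+\frac{5x}6\Big).
\]
It remains to show that $\Xi\leq1$, which is done in the next two lemmas.

\begin{lemma}
If $(\eta,y)$ is admissible and $z\geq1$, then $\Xi\leq1$.
\end{lemma}

\begin{proof}
We have
\[
\Big(1+\frac{7u}8\Big)z-A=\frac x{24}\big(16-12x-\rho(3-x)\big).
\]
This is nonnegative if $\rho\leq1/3$ and $x\leq9/7$, and also if $\rho\leq3/7$ and $x\leq1$. In both situations
\begin{equation}\label{eq:Xi}
\Xi\leq u+2\eta\Big(\rho+\frac u3\Big)+\rho\Big(1+\frac{5u}{24}-\frac{7u^2}{12}\Big).
\end{equation}

Suppose that $\eta\leq1/4$ and $x\leq9/7$; this includes all pairs of type (b). Then $\rho\leq1/3$ and $u\leq3/7$. On this range the right-hand side of \eqref{eq:Xi} increases in each of $\eta$, $\rho$ and $u$. Hence $\Xi\leq\frac37+\frac5{21}+\frac{55}{168}=\frac{167}{168}$.

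For a pair of type (c) we have $x\leq1$ and $u=y-(1-y)\rho\leq0.47-0.53\rho$. The last bracket in \eqref{eq:Xi} never exceeds $1.02$. Hence $\Xi\leq1.2u+1.62\rho\leq0.564+0.984\rho<1$.

The remaining pairs are of type (a) with $x>9/7$. From $16/7<z\leq e^{1-\eta}$ we get $\eta<0.18$, $\rho<0.21$, $x<1.72$ and $u<0.37$. Then $A/z\leq1+u+x^2/(2z)<1.92$, and $\Xi<0.37+0.13+0.41<1$.
\end{proof}

\begin{lemma}
If $y_*\leq y\leq\eta\leq 3/10$, then $\Xi\leq1$.
\end{lemma}

\begin{proof}
Let $v=1-z$, $m=\rho/z$ and $p=1-v/3+v^2/2$. Then $u=-\rho v$, and
\[
\Big(1-\frac{2u}3\Big)A\leq p+\rho v\Big(-\frac13+\frac{11v}{18}+\frac{v^2}3\Big)\leq p+\rho v\Big(v-\frac13\Big).
\]
Using $2\eta\leq3/5$, we obtain
\[
\Xi\leq mp+\rho\Big(\frac35-\frac{6v}5+mv\Big(v-\frac13\Big)\Big).
\]
If $v\leq1/2$, then $p\leq1$ and $m\leq\rho(1+2v)<1$. This gives $\Xi\leq\rho(1.6+v)\leq0.9$.

Let $v\geq1/2$ and write $t_*=\frac83B$. Since $y_*\geq t_*-t_*^2/2$, we have $1/y_*\leq1/t_*+3/5$. By \eqref{eq:B},
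\[
m\leq\frac{\rho\eta}{y_*}\leq\frac34+\frac\rho4+\frac35\rho\eta\leq\frac34+0.43\rho<0.94 .
\]
If $v\leq2/3$, then $p\leq1$. If $v\geq2/3$, then $p\leq\frac76-\frac z2$, so $mp\leq\frac76m-\frac\rho2<0.88$. In both cases $mp<0.94$, and therefore
\[
\Xi<0.94+\rho\Big(v^2-\frac{23}{15}v+\frac35\Big)\leq0.94+\frac37\cdot\frac1{12}<1 .\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:ineq}.

\section{Concluding remarks}\label{sec:conclude}

\noindent{\bf Total influence.}
Proposition~\ref{prop:contract} also controls the total influence of a vertex. Fix a boundary condition and two colors $i,j$ that are feasible at $r$. Let $I_n$ be the sum, over the free vertices $v$ at distance $n\geq1$ from $r$, of the total variation distance between the laws of $\mathbf\Phi(v)$ given $\mathbf\Phi(r)=i$ and given $\mathbf\Phi(r)=j$. Then
\[
I_n\leq16(d+1)\varrho^{\,n-1},
\]
where $\varrho<1$ in part (i) of the Main Theorem and $\varrho=1$ in part (ii).

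To see this, give each such $v$ an external field $e^{xf_v}$ with $f_v:[q]\to\{0,1\}$. For suitable $f_v$, the quantity $I_n$ is the derivative at $x=0$ of $\log(P_i/P_j)$ at the root. The tangent vectors at depth $n$ have length at most $4$ by \eqref{eq:upper}. Those at the children of $r$ then have length at most $4\varrho^{\,n-1}$, and $|h_k|\leq2\|\dot y\|_y$ gives the bound. The case $w=0$ again follows by continuity.

Strong spatial mixing and decay of total influence are the two properties of trees that \cite{CLMM} uses to analyze Glauber dynamics on graphs of large girth. We have not carried out that transfer here.

\medskip
\noindent{\bf The case $q=d+1$.}
The Gibbs measure is unique for all $w>0$ in this case \cite{WXY}, and we expect strong spatial mixing to hold for all $w>0$ as well. Our proof does not reach $0<w<\frac1{d+2}$, for two reasons. As $w\to0$ a free vertex can be almost frozen to one color, so that Lemma~\ref{lem:domain} fails and $K(y,b)$ can become negative. In addition, a pinned neighbor limits the shift to size $O(w)$, which is too small for Lemma~\ref{lem:budget}. A length function that also depends on which colors are available to the parent may overcome both difficulties.

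\end{document}
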